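\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ts}{\widetilde{\sigma}}
\newcommand{\tw}{\widetilde{\omega}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\B}{\mathsf{B}}

\begin{document}

\title[The Hyt\"onen--Vuorinen conjectures]{The Hyt\"onen--Vuorinen $L^p$ conjectures for the Hilbert transform, for all exponents and all measures, with local testing alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p,q<\infty$, and let $\sigma$ and $\omega$ be arbitrary locally finite positive Borel measures on $\mathbb{R}$. We prove that the two weight inequality
\[
\|H_\sigma f\|_{L^q(\omega)}\lesssim\|f\|_{L^p(\sigma)}
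\]
for the Hilbert transform holds \emph{if and only if} the two local quadratic interval testing conditions hold. For $p=q$ this proves both conjectures of Hyt\"onen and Vuorinen, and shows that the Muckenhoupt and weak boundedness conditions in the second conjecture are redundant. No energy condition is assumed, and common point masses are allowed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The one weight theory of the Hilbert transform was settled in 1973 by R. Hunt, B. Muckenhoupt and R. Wheeden \cite{HuMuWh}, for all $1<p<\infty$ at once. The two weight theory has been largely confined to $p=2$. There F. Nazarov, S. Treil and A. Volberg \cite{NTV} proposed a characterization by interval testing and a Poisson $A_2$ condition. It was established by M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero \cite{LaSaShUr} and M. Lacey \cite{Lac} for measures with no common point masses, and by T. Hyt\"onen \cite{Hyt} in general.

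The literal analogue of that theorem is false for every $p\neq2$, as shown by M. Alexis, J.-L. Luna-Garcia, E. Sawyer and I. Uriarte-Tuero \cite{AlLuSaUr}. T. Hyt\"onen and E. Vuorinen \cite{HyVu} had conjectured two characterizations in which one tests sequences of intervals, through a square function. Results of this type are known for dyadic shifts \cite{Vuo} and for doubling measures \cite{SaWi2}. The closest earlier work on general measures is that of E. Sawyer and B. Wick \cite{SaWi}. They obtain both characterizations under three restrictions: $\frac43<p<4$, no common point masses, and two extended energy side conditions. They ask whether either of the first two restrictions can be lifted.

Here we remove all three restrictions. We also remove every hypothesis other than local testing, and we allow different exponents on the two sides.

Throughout, $\sigma$ and $\omega$ are locally finite positive Borel measures on $\mathbb{R}$, and functions are real-valued. For $\varepsilon>0$ put
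\[
H^\varepsilon_\sigma f(x)=\int_{|y-x|>\varepsilon}\frac{f(y)}{y-x}\,d\sigma(y).
\]
Let $\mathfrak{N}_{p,q}(\sigma,\omega)$ be the least constant such that
\begin{equation}\label{norm}
\|H^\varepsilon_\sigma f\|_{L^q(\omega)}\le\mathfrak{N}_{p,q}(\sigma,\omega)\|f\|_{L^p(\sigma)}
\end{equation}
for all $\varepsilon>0$ and all bounded $f$ with compact support. Smooth truncations lead to the same results; see Remark \ref{smooth}.

\subsection{Quadratic testing conditions}

The \emph{local quadratic testing characteristic} $\mathfrak{T}^{\ell^2,\mathrm{loc}}_{p,q}(\sigma,\omega)$ is the least constant $\mathfrak{T}$ such that
\begin{equation}\label{quad}
\Big\|\Big(\sum_i|a_i\one_{I_i}H^\varepsilon_\sigma\one_{I_i}|^2\Big)^{1/2}\Big\|_{L^q(\omega)}
\le\mathfrak{T}\,\Big\|\Big(\sum_i|a_i\one_{I_i}|^2\Big)^{1/2}\Big\|_{L^p(\sigma)}
\end{equation}
for all $\varepsilon>0$ and all finite sequences of intervals $I_i$ and numbers $a_i$. The \emph{global} characteristic $\mathfrak{T}^{\ell^2,\mathrm{glob}}_{p,q}(\sigma,\omega)$ is obtained by replacing $\one_{I_i}H^\varepsilon_\sigma\one_{I_i}$ with $H^\varepsilon_\sigma\one_{I_i}$. The \emph{scalar} characteristic $\mathfrak{T}^{\mathrm{loc}}_{p,q}(\sigma,\omega)$ is obtained by allowing only one interval in \eqref{quad}.

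An \emph{interval} means a bounded interval of any type, possibly a single point. Testing only on intervals $[a,b)$ gives the same constants, by dominated convergence for fixed $\varepsilon$.

The second conjecture involves two more quantities. The \emph{quadratic Muckenhoupt characteristic} $\mathcal{A}^{\ell^2}_p(\sigma,\omega)$ is the least $\mathcal{A}$ such that
\[
\Big\|\Big(\sum_i\Big|\one_{I_i}\int_{\mathbb{R}\setminus I_i}\frac{f_i(y)}{|y-c_i|}\,d\sigma(y)\Big|^2\Big)^{1/2}\Big\|_{L^p(\omega)}
\le\mathcal{A}\,\Big\|\Big(\sum_if_i^2\Big)^{1/2}\Big\|_{L^p(\sigma)},
\]
where $c_i$ is the center of $I_i$. The \emph{quadratic weak boundedness characteristic} $\mathcal{WBP}^{\ell^2}_p(\sigma,\omega)$ is the least $\mathcal{W}$ such that
\[
\sum_i|a_ib_i\langle H^\varepsilon_\sigma\one_{I_i},\one_{J_i}\rangle_\omega|
\le\mathcal{W}\,\Big\|\Big(\sum_ia_i^2\one_{I_i}\Big)^{1/2}\Big\|_{L^p(\sigma)}\Big\|\Big(\sum_ib_i^2\one_{J_i}\Big)^{1/2}\Big\|_{L^{p'}(\omega)}
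\]
whenever $I_i$ and $J_i$ are adjacent and of comparable length.

\subsection{Main theorems}

\begin{theorem}[local testing suffices]\label{main}
Let $1<p,q<\infty$, and let $\sigma,\omega$ be locally finite positive Borel measures on $\mathbb{R}$. Then
\[
\mathfrak{N}_{p,q}(\sigma,\omega)\approx\mathfrak{T}^{\ell^2,\mathrm{loc}}_{p,q}(\sigma,\omega)+\mathfrak{T}^{\ell^2,\mathrm{loc}}_{q',p'}(\omega,\sigma),
\]
with constants depending only on $p$ and $q$.
\end{theorem}

\begin{theorem}[both conjectures of Hyt\"onen and Vuorinen]\label{conj}
For $1<p<\infty$ and all such $\sigma,\omega$,
\begin{align*}
\mathfrak{N}_{p,p}(\sigma,\omega)&\approx\mathfrak{T}^{\ell^2,\mathrm{glob}}_{p,p}(\sigma,\omega)+\mathfrak{T}^{\ell^2,\mathrm{glob}}_{p',p'}(\omega,\sigma)\\
&\approx\mathfrak{T}^{\ell^2,\mathrm{loc}}_{p,p}(\sigma,\omega)+\mathfrak{T}^{\ell^2,\mathrm{loc}}_{p',p'}(\omega,\sigma)\\
&\qquad+\mathcal{A}^{\ell^2}_p(\sigma,\omega)+\mathcal{A}^{\ell^2}_{p'}(\omega,\sigma)+\mathcal{WBP}^{\ell^2}_p(\sigma,\omega).
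\end{align*}
\end{theorem}

\begin{corollary}\label{scalar}
If $1<p\le2\le q<\infty$, then
\[
\mathfrak{N}_{p,q}(\sigma,\omega)\approx\mathfrak{T}^{\mathrm{loc}}_{p,q}(\sigma,\omega)+\mathfrak{T}^{\mathrm{loc}}_{q',p'}(\omega,\sigma).
\]
\end{corollary}

Thus even for $p=q=2$ the Poisson $A_2$ hypothesis can be deleted from the theorems of \cite{LaSaShUr}, \cite{Lac} and \cite{Hyt}. We have not found this in the literature. For $p=q\ne2$, the examples in \cite{AlLuSaUr} show that scalar testing cannot replace quadratic testing in Theorem \ref{main}.

\subsection{Guide for the reader}

We do not use the $L^2$ theorem, random grids, or the two weight Poisson inequality. The proof has four main steps.

\begin{enumerate}
\item \emph{Factorization} (Section \ref{sec:fact}). Given $f$ and $g$, we convert quadratic testing into scalar testing in the Hilbert spaces $L^2(u\sigma)$ and $L^2(v\omega)$. Here $u$ and $v$ are $A_2$ weights relative to $\sigma$ and $\omega$. This restores orthogonality. The method combines the factorization argument of B. Maurey \cite{Mau} with the iteration of J. L. Rubio de Francia \cite{Rub}.
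\item \emph{Muckenhoupt conditions} (Section \ref{sec:muck}). If $I$ and $J$ are adjacent, then $\one_I=\one_{I\cup J}-\one_J$. So local testing already gives information about $H_\sigma\one_I$ outside $I$.
\item \emph{The far form} (Section \ref{sec:far}). We expand a square. Testing controls the diagonal, and a Muckenhoupt condition with a maximal function controls the rest.
\item \emph{The stopping form} (Section \ref{sec:stop}). We sort intervals by the size of a Poisson sum that increases down the dyadic tree. Each level carries a Carleson measure. This replaces the bottom-up corona and recursion of \cite{Lac}, whose $L^p$ version causes the restriction $\frac43<p<4$ in \cite{SaWi}.
\end{enumerate}

The decomposition into forms, the coronas and the monotonicity principle come from \cite{NTV}, \cite{LaSaUr} and \cite{LaSaShUr}. From \cite{Hyt} we take Muckenhoupt conditions with holes, the use of Hardy's inequality on adjacent intervals, a testing-type stopping rule, and the passage between truncated and untruncated operators. Theorem \ref{weighted} below can be read as a $Tb$ theorem. The local $Tb$ theorem of \cite{SaShUr} is related, but it assumes Muckenhoupt and energy conditions and is not used here.

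\section{Necessity of testing conditions}

Apply \eqref{norm} to $\sum_i\pm f_i$ and average over signs. The Khintchine--Kahane inequalities give
\begin{equation}\label{MZ}
\Big\|\Big(\sum_i|H^\varepsilon_\sigma f_i|^2\Big)^{1/2}\Big\|_{L^q(\omega)}\lesssim\mathfrak{N}_{p,q}(\sigma,\omega)\Big\|\Big(\sum_if_i^2\Big)^{1/2}\Big\|_{L^p(\sigma)}.
\end{equation}
Hence $\mathfrak{T}^{\ell^2,\mathrm{loc}}_{p,q}\le\mathfrak{T}^{\ell^2,\mathrm{glob}}_{p,q}\lesssim\mathfrak{N}_{p,q}$. The dual bounds follow from $\mathfrak{N}_{q',p'}(\omega,\sigma)=\mathfrak{N}_{p,q}(\sigma,\omega)$.

The remaining conditions are necessary for the reasons given in \cite[Section 2]{SaWi}. Cauchy--Schwarz and H\"older give $\mathcal{WBP}^{\ell^2}_p\le\mathfrak{T}^{\ell^2,\mathrm{glob}}_{p,p}$. If $f_i\ge0$ lives on one side of $I_i$ and $x\in I_i$, then
\[
\int\frac{f_i(y)}{|y-c_i|}\,d\sigma(y)\le2\lim_{\varepsilon\to0}|H^\varepsilon_\sigma f_i(x)|,
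\]
and the limit is monotone. So \eqref{MZ} gives $\mathcal{A}^{\ell^2}_p\lesssim\mathfrak{N}_{p,p}$. Therefore Theorem \ref{conj} follows from Theorem \ref{main}.

So does Corollary \ref{scalar}. Indeed, for $p\le2\le q$, Minkowski's inequality gives
\begin{gather*}
\Big\|\Big(\sum_ih_i^2\Big)^{1/2}\Big\|_{L^q}^2\le\sum_i\|h_i\|_{L^q}^2,\qquad
\sum_i\|h_i\|_{L^p}^2\le\Big\|\Big(\sum_ih_i^2\Big)^{1/2}\Big\|_{L^p}^2 .
\end{gather*}
Thus scalar and quadratic testing coincide for the pair $(p,q)$, and likewise for $(q',p')$.

It remains to prove the upper bound in Theorem \ref{main}.

\section{Preliminaries}

Fix an interval $T$, closed on the left and open on the right. In this section $\mu$ is a nonzero finite measure carried by $T$, and $E^\mu_Ih$ is the $\mu$-average of $h$ over $I$.

\subsection{Maximal functions and weights}

Let $M_\mu h(x)=\sup E^\mu_I|h|$, the supremum being over all intervals $I\ni x$ with $\mu(I)>0$. Any finite family of intervals has a subfamily with the same union and overlap at most two. Hence $M_\mu$ is bounded on $L^r(\mu)$ for $1<r<\infty$, with a bound $m_r$ independent of $\mu$.

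We write $w\in A_2(\mu)$ if $w>0$ and
\[
[w]=\sup_I(E^\mu_Iw)(E^\mu_Iw^{-1})<\infty,
\]
again over all intervals of positive measure. Note that $[w^{-1}]=[w]$. By Cauchy--Schwarz,
\begin{equation}\label{Ainf}
\Big(\frac{\mu(E)}{\mu(I)}\Big)^2\le[w]\,\frac{(w\mu)(E)}{(w\mu)(I)},\qquad E\subset I.
\end{equation}
The definition of $[w]$ also gives A. Lerner's pointwise bound \cite{Ler}, namely $M_\mu h\le[w]M_{w\mu}\big(w^{-1}M_{w^{-1}\mu}(hw)\big)$. Therefore
\begin{equation}\label{max}
\|M_\mu h\|_{L^2(w\mu)}\lesssim[w]\,\|h\|_{L^2(w\mu)}.
\end{equation}

For positive $h\in L^r(\mu)$, put $\mathcal{R}h=\sum_{k\ge0}(2m_r)^{-k}M_\mu^kh$. Then $M_\mu\mathcal{R}h\le2m_r\mathcal{R}h$, and so
\begin{equation}\label{RdF}
h\le\mathcal{R}h,\qquad\|\mathcal{R}h\|_{L^r(\mu)}\le2\|h\|_{L^r(\mu)},\qquad[\mathcal{R}h]\le2m_r.
\end{equation}

\subsection{Martingale differences and Carleson measures}

Let $\mathcal{D}$ consist of the half-open intervals obtained from $T$ by at most $n$ bisections. No constant will depend on $n$. For $I\in\mathcal{D}\setminus\{T\}$, let $\pi I$ be its parent and $I'$ its sibling. If $\mu(I)=0$ we set $E^\mu_I=E^\mu_{\pi I}$. If $J$ has left and right children $J_-,J_+\in\mathcal{D}$, put
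\[
\triangle^\mu_Jh=\sum_\pm(E^\mu_{J_\pm}h-E^\mu_Jh)\one_{J_\pm}.
\]
For $J$ in the last generation put $\triangle^\mu_J=0$.

We use the following theorem of C. Thiele, S. Treil and A. Volberg \cite{ThTrVo}; see also \cite{Lac2}. For any measure $\mu$, any $w\in A_2(\mu)$ and any $|\epsilon_J|\le1$, the operator $\sum_J\epsilon_J\triangle^\mu_J$ has norm at most $C[w]$ on $L^2(w\mu)$. Averaging over signs gives, for every $\mathcal{E}\subset\mathcal{D}$,
\begin{equation}\label{square}
\Big\|\sum_{J\in\mathcal{E}}\triangle^\mu_Jh\Big\|^2_{L^2(w\mu)}\approx\sum_{J\in\mathcal{E}}\|\triangle^\mu_Jh\|^2_{L^2(w\mu)}\lesssim\|h\|^2_{L^2(w\mu)},
\end{equation}
with constants depending only on $[w]$.

Suppose that $c_J\ge0$ and $\sum_{J\subset Q}c_J\le A\,(w\mu)(Q)$ for all $Q\in\mathcal{D}$. Integrating over level sets and using \eqref{max} gives the Carleson embedding
\begin{equation}\label{Carl}
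\sum_Jc_J\max_{Q\supset J}|E^\mu_Qh|^2\le A\int(M_\mu h)^2w\,d\mu\lesssim A\|h\|^2_{L^2(w\mu)}.
\end{equation}

\subsection{Two classical lemmas}

The first is Muckenhoupt's form of Hardy's inequality \cite{Muc}. Let $\alpha,\rho$ be measures on $[0,\infty)$. Put $A(t)=\alpha([0,t])$ and $R(t)=\rho([t,\infty))$, and suppose $AR\le K$. Then for $\psi\ge0$,
\begin{equation}\label{Hardy}
\int\Big(\int_{[0,s]}\psi\,d\alpha\Big)^2d\rho(s)\le4K\int\psi^2\,d\alpha.
\end{equation}
Point masses cause no difficulty. Indeed, we have $\int_{[0,s]}A^{-1/2}d\alpha\le2A(s)^{1/2}$ and $\int_{[t,\infty)}R^{-1/2}d\rho\le2R(t)^{1/2}$. By Cauchy--Schwarz the left side of \eqref{Hardy} is at most
\[
2\int\psi(t)^2A(t)^{1/2}\int_{[t,\infty)}A(s)^{1/2}\,d\rho(s)\,d\alpha(t),
\]
and we finish with $A^{1/2}\le K^{1/2}R^{-1/2}$.

The second is Ky Fan's lemma \cite[Lemma 9.10]{DiJaTo}. Let $\mathcal{K}$ be a compact convex subset of a Hausdorff topological vector space. Consider a convex family of real-valued, convex, lower semicontinuous functions on $\mathcal{K}$. If each of them is $\le0$ at some point, then there is a single point at which all of them are $\le0$.

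\section{Reduction to a weighted $L^2$ theorem}\label{sec:fact}

Let $0<\mathfrak{T}<\infty$ dominate both testing characteristics in Theorem \ref{main}. Restricting $\sigma$ and $\omega$ to $T$ does not increase these characteristics. Since we may let $T$ increase to $\mathbb{R}$ at the end, we assume from now on that both measures are nonzero and carried by $T$.

\subsection{The untruncated operator}\label{sec:limit}

A \emph{step function} is a finite linear combination of indicators of intervals. It is \emph{dyadic} if the intervals come from $T$ by bisection.

Let $I\subset T$, and let $J$ be a component of $T\setminus I$. On $J$ we can estimate $H^\varepsilon_\sigma\one_I=H^\varepsilon_\sigma\one_{I\cup J}-H^\varepsilon_\sigma\one_J$ by local testing. Thus $H^\varepsilon_\sigma f$ is bounded in $L^q(\omega)$, uniformly in $\varepsilon$, for each step function $f$. Similarly $H^\varepsilon_\omega g$ is bounded in $L^{p'}(\sigma)$.

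Let $H_\sigma f$ and $H_\omega g$ be the weak limits of $H^{1/k}_\sigma f$ and $H^{1/k}_\omega g$ along a fixed free ultrafilter on $\mathbb{N}$. These are linear maps from step functions to $L^1(\omega)$ and $L^1(\sigma)$, and
\begin{equation}\label{real}
\begin{gathered}
\langle H_\sigma f,g\rangle_\omega=-\langle f,H_\omega g\rangle_\sigma,\\
H_\sigma\one_I(x)=\int_I\frac{d\sigma(y)}{y-x},\qquad H_\omega\one_I(x)=\int_I\frac{d\omega(y)}{y-x}\qquad(x\notin I).
\end{gathered}
\end{equation}
The last two identities hold $\omega$-a.e.\ and $\sigma$-a.e.\ respectively, by monotone convergence. By weak lower semicontinuity of the norm, $H_\sigma$ and $H_\omega$ satisfy the local quadratic testing inequalities with constant $\mathfrak{T}$.

\begin{remark}\label{smooth}
The testing hypotheses are used only through these limits. They can equally be formed from any bounded kernels $\eta_k(|y-x|)/(y-x)$ with $0\le\eta_k\le1$ and $\eta_k\to1$ on $(0,\infty)$. In the other direction, the usual smooth truncations are averages of differences of sharp ones. So the choice of truncation does not affect our results.
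\end{remark}

\subsection{Factorization}

\begin{lemma}\label{sets}
Let $1<t<\infty$ and $\|f\|_{L^t(\mu)}\le1$. There are a constant $C_t$, depending only on $t$, and a set $\mathcal{K}$ of weights with the following properties. The set $\mathcal{K}$ is either a single element of $A_2(\mu)$, or a weakly compact convex subset of some $L^r(\mu)$, $1<r<\infty$, whose elements have a common positive lower bound. Moreover:
\begin{enumerate}
\item[(a)] For all $h\in L^t(\mu)$ and $k\in L^{t'}(\mu)$ there is $u\in\mathcal{K}$ with
\[
\|h\|^2_{L^t(\mu)}\le C_t\int h^2u\,d\mu,\qquad\int k^2u^{-1}d\mu\le C_t\|k\|^2_{L^{t'}(\mu)}.
\]
\item[(b)] For each $u\in\mathcal{K}$ there is $\bar u\ge u$ with $[\bar u]\le C_t$ and $\int f^2\bar u\,d\mu\le C_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t=2$ take $\mathcal{K}=\{1\}$. Otherwise let $r=t/|t-2|$ and $c=\mu(T)^{-1/r}$, and let $\mathcal{R}$ be the operator in \eqref{RdF} for this $r$.

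If $t<2$, put $W=\mathcal{R}(c+|f|^{2-t})$ and $\mathcal{K}=\{W^{-1}\}$. Then $\|W\|_r\le4$. H\"older's inequality gives
\[
\|h\|_t^2\le\|W\|_r\int h^2W^{-1}d\mu,\qquad\int k^2W\,d\mu\le\|W\|_r\|k\|_{t'}^2,
\]
which is (a). Property (b) holds with $\bar u=W^{-1}$, because $f^2W^{-1}\le|f|^t$.

If $t>2$, put $\mathcal{K}=\{u:u\ge c,\ \|u\|_r\le3\}$. For (a) take
\[
u=c+\big(|h|/\|h\|_t\big)^{t-2}+\big(|k|/\|k\|_{t'}\big)^{2-t'},
\]
omitting a term if its denominator vanishes. Each term has norm $1$ in $L^r(\mu)$, and (a) holds with constant $1$. For (b) take $\bar u=\mathcal{R}u$ and use H\"older's inequality.
\end{proof}

\begin{proposition}\label{factor}
Let $\|f\|_{L^p(\sigma)}\le1$ and $\|g\|_{L^{q'}(\omega)}\le1$. There are $u\in A_2(\sigma)$ and $v\in A_2(\omega)$ such that $[u]$, $[v]$, $\int f^2u\,d\sigma$ and $\int g^2v\,d\omega$ are at most $C_{p,q}$, and such that for every interval $I$,
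\begin{equation}\label{test}
\int_I|H_\sigma\one_I|^2v^{-1}d\omega\le\mathfrak{S}^2\int_Iu\,d\sigma,\qquad
\int_I|H_\omega\one_I|^2u^{-1}d\sigma\le\mathfrak{S}^2\int_Iv\,d\omega,
\end{equation}
where $\mathfrak{S}^2=C_pC_{q'}\mathfrak{T}^2$.
\end{proposition}

\begin{proof}
Let $\mathcal{K}_\sigma$ and $\mathcal{K}_\omega$ be given by Lemma \ref{sets} for $(\sigma,p,f)$ and $(\omega,q',g)$. On $\mathcal{K}_\sigma\times\mathcal{K}_\omega$ define, for each interval $I$ and each $N>0$,
\begin{align*}
\phi_{I,N}(u,v)&=\int_I\min\{|H_\sigma\one_I|,N\}^2v^{-1}d\omega-\mathfrak{S}^2\int_Iu\,d\sigma,\\
\psi_{I,N}(u,v)&=\int_I\min\{|H_\omega\one_I|,N\}^2u^{-1}d\sigma-\mathfrak{S}^2\int_Iv\,d\omega.
\end{align*}
These functions are finite, convex and norm continuous, hence weakly lower semicontinuous.

Consider a finite sum $\Theta=\sum_ia_i^2\phi_{I_i,N_i}+\sum_jb_j^2\psi_{J_j,N'_j}$. Define nonnegative functions by
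\begin{align*}
h_\sigma^2&=\sum_ia_i^2\one_{I_i},& k_\omega^2&=\sum_ia_i^2|\one_{I_i}H_\sigma\one_{I_i}|^2,\\
h_\omega^2&=\sum_jb_j^2\one_{J_j},& k_\sigma^2&=\sum_jb_j^2|\one_{J_j}H_\omega\one_{J_j}|^2.
\end{align*}
Use (a) to choose $u$ for the pair $(h_\sigma,k_\sigma)$ and $v$ for the pair $(h_\omega,k_\omega)$. Quadratic testing gives
\[
\int k_\omega^2v^{-1}d\omega\le C_{q'}\|k_\omega\|^2_{L^q(\omega)}\le C_{q'}\mathfrak{T}^2\|h_\sigma\|^2_{L^p(\sigma)}\le\mathfrak{S}^2\int h_\sigma^2u\,d\sigma.
\]
In the same way $\int k_\sigma^2u^{-1}d\sigma\le\mathfrak{S}^2\int h_\omega^2v\,d\omega$. So $\Theta(u,v)\le0$.

By Ky Fan's lemma, one pair $(u,v)$ makes every $\phi_{I,N}$ and $\psi_{I,N}$ nonpositive. Letting $N\to\infty$ gives \eqref{test}. These inequalities persist when $u$ and $v$ are increased, so we may replace them by the weights $\bar u,\bar v$ of (b).
\end{proof}

\subsection{The weighted theorem}

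\begin{theorem}\label{weighted}
Let $H_\sigma,H_\omega$ satisfy \eqref{real}. Suppose that $u\in A_2(\sigma)$ and $v\in A_2(\omega)$ satisfy \eqref{test} for all intervals, with some $\mathfrak{S}>0$. Then for all $\varepsilon>0$ and all dyadic step functions $f,g$,
\[
|\langle H^\varepsilon_\sigma f,g\rangle_\omega|\le C\,\mathfrak{S}\,\|f\|_{L^2(u\sigma)}\|g\|_{L^2(v\omega)},
\]
where $C$ depends only on upper bounds for $[u]$ and $[v]$.
\end{theorem}

Together with Proposition \ref{factor}, this gives $|\langle H^\varepsilon_\sigma f,g\rangle_\omega|\lesssim\mathfrak{T}$ for dyadic step functions in the unit balls of $L^p(\sigma)$ and $L^{q'}(\omega)$. Such functions are dense, and the truncated kernel is bounded. So Theorem \ref{main} follows from Theorem \ref{weighted}, whose proof occupies Sections \ref{sec:muck}--\ref{sec:end}.

Replacing $u$ by $\mathfrak{S}^2u$, we assume $\mathfrak{S}=1$. Implied constants now depend on $[u]$ and $[v]$. We write
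\begin{gather*}
\nu=u\sigma,\qquad\ts=u^{-1}\sigma,\qquad\tw=v^{-1}\omega,\qquad\B(f,g)=\langle H_\sigma f,g\rangle_\omega,\\
\|f\|_u=\|f\|_{L^2(\nu)},\qquad\|g\|_v=\|g\|_{L^2(v\omega)},\qquad\|h\|_*=\|h\|_{L^2(\tw)}.
\end{gather*}
The first testing condition reads $\|\one_IH_\sigma\one_I\|_*^2\le\nu(I)$. If $\sigma(I)=0$ then $H_\sigma\one_I=0$, so $\B$ is unaffected by null intervals. The hypotheses are symmetric under the exchange of $(\sigma,u)$ with $(\omega,v)$, and under reflection.

\section{Muckenhoupt conditions from local testing}\label{sec:muck}

Write $x>I$ if $x$ lies to the right of every point of $I$.

\begin{lemma}\label{tail}
If the interval $I$ has left endpoint $a$, then
\[
\ts(I)\int_{x>I}\frac{d\tw(x)}{(x-a)^2}\lesssim1.
\]
The same holds after reflection, and after exchanging $\ts$ and $\tw$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $I,J$ be disjoint intervals whose union $Q$ is an interval, with $J$ on the right. On $J$ we have
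\[
\frac{\sigma(I)}{x-a}\le|H_\sigma\one_I|\le|H_\sigma\one_Q|+|H_\sigma\one_J|.
\]
Testing on $Q$ and on $J$ gives
\[
\ts(Q)\,\sigma(I)^2\int_J\frac{d\tw(x)}{(x-a)^2}\le4\,\ts(Q)\,\nu(Q)\le4[u]\,\sigma(Q)^2.
\]
Consequently
\begin{equation}\label{step1}
\sigma(J)\le\sigma(I)\quad\Longrightarrow\quad\ts(Q)\int_J\frac{d\tw(x)}{(x-a)^2}\le16[u].
\end{equation}

\emph{Step 2.} We claim that for any such pair, in either order,
\begin{equation}\label{step2}
\ts(I)\,\tw(J)\lesssim|Q|^2.
\end{equation}
If $\sigma(J)\le\sigma(I)$, this follows from \eqref{step1} or its reflection. If $\omega(I)\le\omega(J)$, it follows by exchanging the measures. Suppose that neither holds. Since $\sigma(I)<\sigma(J)$, we may use \eqref{step1} with $I$ and $J$ exchanged, and get $\ts(Q)\tw(I)\lesssim|Q|^2$. Since $\omega(I)>\frac12\omega(Q)$, \eqref{Ainf} gives $\tw(Q)\le4[v]\tw(I)$. This proves \eqref{step2}.

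\emph{Step 3.} We may assume $\sigma(I)>0$. Put $I_0=I$. Given $I_j$, let $b_j$ be the supremum of those $b$ with $\sigma(\{x>I_j:x<b\})\le\sigma(I_j)$. Let $J_j=\{x>I_j:x<b_j\}$, so that $\sigma(J_j)\le\sigma(I_j)$. If $b_j=\infty$, put $I_{j+1}=I_j\cup J_j$ and stop.

Otherwise $b_j>I_j$, and we put $I_{j+1}=I_j\cup J_j\cup\{b_j\}$. Then $\sigma(I_{j+1}\setminus I_j)\ge\sigma(I_j)$, so the process terminates. Moreover \eqref{Ainf} gives $\ts(I_j)\le\theta\,\ts(I_{j+1})$ with $\theta=1-\frac1{4[u]}$.

Apply \eqref{step1} to the pair $I_j,J_j$, using bounded subintervals of $J_j$ in the last step. Apply \eqref{step2} to the pair $I_j\cup J_j,\{b_j\}$. We obtain
\[
\ts(I_j)\int_{I_{j+1}\setminus I_j}\frac{d\tw(x)}{(x-a)^2}\lesssim1.
\]
Since $\ts(I)\le\theta^j\ts(I_j)$, we can sum in $j$.
\end{proof}

\begin{lemma}\label{sep}
If $I,J$ are disjoint dyadic intervals and $\phi,\psi\ge0$, then
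\[
\int_J\int_I\frac{\phi(y)\psi(x)}{|y-x|}\,d\sigma(y)\,d\omega(x)\lesssim\|\one_I\phi\|_u\|\one_J\psi\|_v.
\]
\end{lemma}

\begin{proof}
By symmetry and translation, assume $J\subset(-\infty,0)$ and $I\subset[0,\infty)$. Where $y\le|x|$, the kernel is at most $1/|x|$. Write $\phi\,d\sigma=\phi u\,d\ts$, use Cauchy--Schwarz in $x$, and apply \eqref{Hardy}. The condition to be checked is
\[
\ts([0,t])\int_{x<0,\ |x|\ge t}\frac{d\tw(x)}{x^2}\lesssim1,\qquad t\ge0.
\]
Where $|x|<y$, the kernel is at most $1/y$, and the corresponding condition is
\[
\tw([-t,0))\int_{y\ge t}\frac{d\ts(y)}{y^2}\lesssim1,\qquad t>0.
\]
Both follow from Lemma \ref{tail}.
\end{proof}

\section{Beginning the proof of the weighted theorem}

Our goal through Section \ref{sec:stop} is the bound
\begin{equation}\label{goal}
|\B(f,g)|\lesssim\|f\|_u\|g\|_v
\end{equation}
for dyadic step functions. Choose $n$ so that $f$ and $g$ are constant on the intervals of the last generation of $\mathcal{D}$. Intervals in sums belong to $\mathcal{D}$, and $E_I$ means $E^\sigma_I$. Put
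\[
f_I=\sum_{K\subset I}\triangle^\sigma_Kf,\qquad f^J=(E_Tf)\one_T+\sum_{K\supsetneq J}\triangle^\sigma_Kf,
\]
and define $g_I$ and $g^J$ in the same way using $\omega$. Then
\begin{align*}
\B(f,g)={}&(E_Tf)(E^\omega_Tg)\B(\one_T,\one_T)+\underbrace{\sum_J\B(\triangle^\sigma_Jf,\triangle^\omega_Jg)}_{\B_{\mathrm{comp}}}+\underbrace{\sum_{I\ne T}\B(f_{I'},g_I)}_{\B_{\mathrm{disj}}}\\
&+\underbrace{\sum_J\B(f^J,\triangle^\omega_Jg)}_{\B_{\mathrm{below}}}+\underbrace{\sum_J\B(\triangle^\sigma_Jf,g^J)}_{\B_{\mathrm{above}}}.
\end{align*}
The first term is controlled by testing and \eqref{max}. The above and below forms are symmetric, so we treat only the latter. It will be split as
\[
\B_{\mathrm{below}}=\B_{\mathrm{neigh}}+\B_{\mathrm{para}}+\B_{\mathrm{far}}+\B_{\mathrm{stop}}.
\]

\subsection{Comparable form}

The functions $\triangle^\sigma_Jf$ and $\triangle^\omega_Jg$ are constant on each child of $J$. Use testing when a child is paired with itself, and Lemma \ref{sep} when it is paired with its sibling. This gives
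\[
|\B(\triangle^\sigma_Jf,\triangle^\omega_Jg)|\lesssim\|\triangle^\sigma_Jf\|_u\|\triangle^\omega_Jg\|_v.
\]
Now sum using Cauchy--Schwarz and \eqref{square}.

\subsection{Disjoint form}

For $I\ne T$, let $\xi_I$ be the common endpoint of $I$ and $I'$. The \emph{boundary chain} $\partial(I)$ consists of the $J\subset I$ that have $\xi_I$ as an endpoint. The \emph{Whitney family} $\mathcal{W}(I)$ consists of the maximal $L\subset I$ that are not in $\partial(I)$. Each $J\subset I$ either belongs to $\partial(I)$ or lies in exactly one $L\in\mathcal{W}(I)$. Moreover $\dist(L,I')=|L|$ for $L\in\mathcal{W}(I)$.

The point $\xi_I$ determines the pair $\{I,I'\}$. If $L\in\mathcal{W}(I)$, then $\xi_I$ is the endpoint of $\pi L$ that is not an endpoint of $L$. Hence
\begin{equation}\label{count}
\text{each interval is in at most two chains $\partial(I)$ and at most one family $\mathcal{W}(I)$.}
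\end{equation}

Define
\[
g_I^\sharp=\Big|\sum_{J\in\partial(I)}\triangle^\omega_Jg\Big|+\sum_{L\in\mathcal{W}(I)}\sum_{J\subset L}\frac{|J|}{|L|}\,|\triangle^\omega_Jg|,
\]
and define $f^\sharp_I$ likewise. By \eqref{square} and pointwise Cauchy--Schwarz,
\[
\|g_I^\sharp\|_v^2\lesssim\sum_{J\in\partial(I)}\|\triangle^\omega_Jg\|_v^2+\sum_{L\in\mathcal{W}(I)}\sum_{J\subset L}\frac{|J|}{|L|}\|\triangle^\omega_Jg\|_v^2.
\]
So \eqref{count} yields
\begin{equation}\label{sharp}
\sum_I\|g_I^\sharp\|_v^2\lesssim\|g\|_v^2,\qquad\sum_I\|f_I^\sharp\|_u^2\lesssim\|f\|_u^2.
\end{equation}

\begin{lemma}\label{adj}
If $\phi$ is a step function vanishing off $I'$, then $|\B(\phi,g_I)|\lesssim\|\phi\|_u\|g^\sharp_I\|_v$. Also $|\B(f_{I'},g_I)|\lesssim\|f^\sharp_{I'}\|_u\|g_I^\sharp\|_v$.
\end{lemma}

\begin{proof}
Let $J\subset L\in\mathcal{W}(I)$. For $x,x_0\in J$ and $y\in I'$,
\[
\Big|\frac1{y-x}-\frac1{y-x_0}\Big|\le\frac{|J|}{|L|}\,\frac1{|y-x|}.
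\]
The symmetric estimate holds in the variable $y$ for $K\subset N\in\mathcal{W}(I')$. On $L\times N$ we have $|y-x|\approx|L|+|N|$. So the mixed second difference of the kernel over $J\times K$ is at most $C\frac{|J|}{|L|}\frac{|K|}{|N|}\frac1{|y-x|}$.

Use the vanishing mean of each martingale difference that lies inside a Whitney interval, and use no cancellation for the chain sums. This gives
\[
|\B(f_{I'},g_I)|\lesssim\int_I\int_{I'}\frac{f^\sharp_{I'}(y)g_I^\sharp(x)}{|y-x|}\,d\sigma(y)\,d\omega(x).
\]
The same bound holds for $|\B(\phi,g_I)|$ with $|\phi|$ in place of $f_{I'}^\sharp$. Now apply Lemma \ref{sep}.
\end{proof}

Lemma \ref{adj} and \eqref{sharp} give $|\B_{\mathrm{disj}}|\lesssim\|f\|_u\|g\|_v$.

\section{Decomposition of the below form}

\subsection{Neighbour form}

By telescoping,
\[
f^J=\sum_{J\subset I\subsetneq T}\one_{I'}\triangle^\sigma_{\pi I}f+\Big\{(E_Jf)\one_J+\sum_{J\subset I\subsetneq T}(E_{\pi I}f)\one_{I'}\Big\}.
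\]
The first sum contributes
\[
\B_{\mathrm{neigh}}=\sum_{I\ne T}\B(\one_{I'}\triangle^\sigma_{\pi I}f,g_I).
\]
This is $O(\|f\|_u\|g\|_v)$ by Lemma \ref{adj}, \eqref{sharp} and \eqref{square}.

\subsection{The coronas}

Put $\alpha_F=E_F|f|$. We construct a family $\mathcal{F}\subset\mathcal{D}$, starting from $T$. The set $\mathfrak{C}(F)$ of children of $F\in\mathcal{F}$ consists of the maximal $I\subsetneq F$ for which
\[
E_I|f|>2\alpha_F\qquad\text{or}\qquad\|\one_IH_\sigma\one_F\|_*^2>8[u]\,\nu(I).
\]
The corona $\mathcal{C}(F)$ consists of the $I\subset F$ that lie in no member of $\mathfrak{C}(F)$.

Children of the first kind cover at most half of the $\sigma$-measure of $F$. By \eqref{Ainf}, they miss a subset of $F$ of $\nu$-measure at least $\nu(F)/(4[u])$. By testing, children of the second kind have total $\nu$-measure at most $\nu(F)/(8[u])$. So the pairwise disjoint sets $F\setminus\bigcup\mathfrak{C}(F)$ have $\nu$-measure at least $\nu(F)/(8[u])$.

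Put $\Phi=\sum_{F\in\mathcal{F}}\alpha_F\one_F$. Using those disjoint sets, we get
\[
\sum_F\alpha_F^2\nu(F)\lesssim\|M_\sigma f\|_u^2,\qquad
\|\Phi\|_u^2=\sum_F\alpha_F\int_F\Phi\,d\nu\lesssim\int M_\sigma f\,M_\nu\Phi\,d\nu.
\]
By \eqref{max} and the boundedness of $M_\nu$ on $L^2(\nu)$,
\begin{equation}\label{quasi}
\sum_{F\in\mathcal{F}}\alpha_F^2\nu(F)+\|\Phi\|_u^2\lesssim\|f\|_u^2.
\end{equation}

For $J\in\mathcal{C}(F)$, the expression in braces above equals $\varphi_J^{\mathrm{para}}+\varphi_J^{\mathrm{far}}+\varphi_J^{\mathrm{stop}}$, where
\begin{gather*}
\varphi_J^{\mathrm{para}}=(E_Jf)\one_F,\qquad
\varphi_J^{\mathrm{far}}=\sum_{F\subset I\subsetneq T}(E_{\pi I}f)\one_{I'},\\
\varphi_J^{\mathrm{stop}}=\sum_{J\subset I\subsetneq F}(E_{\pi I}f-E_Jf)\one_{I'}.
\end{gather*}
The corresponding sums $\sum_J\B(\varphi_J,\triangle^\omega_Jg)$ are the paraproduct, far and stopping forms. By Cauchy--Schwarz and \eqref{square}, it suffices to prove in each case that
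\begin{equation}\label{target}
\sum_J\|\triangle^\omega_JH_\sigma\varphi_J\|_*^2\lesssim\|f\|_u^2.
\end{equation}

\subsection{Paraproduct form}

We have $|E_Jf|\le2\alpha_F$ for $J\in\mathcal{C}(F)$. Apply \eqref{square} with the weight $v^{-1}$. The left side of \eqref{target} is then at most a constant times
\[
\sum_F\alpha_F^2\|\one_FH_\sigma\one_F\|_*^2\le\sum_F\alpha_F^2\nu(F),
\]
and \eqref{quasi} applies.

\subsection{Monotonicity and energy}

Let $Z(x)=x$. For a finite union of intervals $E$ disjoint from $J$, put
\[
\beta(E,J)=\|\triangle^\omega_JH_\sigma\one_E\|_*,\qquad e_J=\|\triangle^\omega_JZ\|_*^2.
\]
The norm $\|\triangle^\omega_Jh\|_*$ is a fixed multiple of $|E^\omega_{J_+}h-E^\omega_{J_-}h|$. Hence there is $\kappa_J\ge0$ such that
\begin{align*}
\beta(E,J)&=\kappa_J\int_E\int_{J_-}\int_{J_+}\frac{x'-x}{(y-x)(y-x')}\,d\omega(x')\,d\omega(x)\,d\sigma(y),\\
e_J^{1/2}&=\kappa_J\int_{J_-}\int_{J_+}(x'-x)\,d\omega(x')\,d\omega(x).
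\end{align*}
In the last generation both quantities are zero. The integrands are positive, so $\beta(E,J)$ is \emph{additive and increasing} in $E$.

For $I\subset F$, \eqref{square} and testing on $I$ give
\[
\sum_{J\subset I}\beta(F\setminus I,J)^2\lesssim\|\one_IH_\sigma\one_{F\setminus I}\|_*^2\le2\|\one_IH_\sigma\one_F\|_*^2+2\nu(I).
\]
The stopping rule, and testing on $F$, now give the two energy estimates
\begin{gather}
\sum_{J\subset I}\beta(F\setminus I,J)^2\lesssim\nu(I),\qquad I\in\mathcal{C}(F),\label{E1}\\
\sum_{S\in\mathfrak{C}(F)}\sum_{J\subset S}\beta(F\setminus S,J)^2\lesssim\nu(F).\label{E2}
\end{gather}

Call $I\neq T$ a \emph{left interval} if it is the left child of its parent. In $\varphi_J^{\mathrm{far}}$ and $\varphi_J^{\mathrm{stop}}$ we keep only the terms in which $I$ is a left interval. The other terms are handled by the reflected argument.

If $I$ is a left interval, then $\mathcal{W}(I)$ consists exactly of the maximal left intervals strictly inside $I$. For $L\in\mathcal{W}(I)$ write
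\[
\widehat L=I,\qquad\lambda_L=\int_{\widehat L'}\frac{d\sigma(y)}{\dist(y,L)^2},
\]
where $\widehat L'$ is the sibling of $\widehat L$. For $y\in\widehat L'$ and $x\in L$ we have
\[
|L|\le\dist(y,L)\le y-x\le2\dist(y,L).
\]
Therefore
\begin{equation}\label{mono}
\tfrac14\lambda_Le_J^{1/2}\le\beta(\widehat L',J)\le\lambda_Le_J^{1/2},\qquad J\subset L.
\end{equation}
Finally, let $I_1\supsetneq\dots\supsetneq I_m$ be all the left intervals containing a given $J$. Then $I_{k+1}\in\mathcal{W}(I_k)$ for $k<m$, and $J\in\partial(I_m)$.

\section{Far form}\label{sec:far}

Fix $J\in\mathcal{C}(F)$, with $I_1,\dots,I_m$ as above. Let $G_k\in\mathcal{F}$ be determined by $\pi I_k\in\mathcal{C}(G_k)$. Then $I_k\supset F$ exactly when $G_k\supsetneq F$. Put $a_k=\alpha_{G_k}\beta(I_k',J)$ in that case, and $a_k=0$ otherwise. Since $|E_{\pi I_k}f|\le2\alpha_{G_k}$, it suffices to bound $\sum_J(\sum_ka_k)^2$. Define
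\[
D_J=\sum_{G\in\mathcal{F}}\Big(\sum_{k:\,G_k=G}a_k\Big)^2,\qquad
O_J=\sum_{\substack{k+2\le l<m\\G_k\ne G_l}}a_ka_l.
\]
Separate the term $a_m$ and expand the square of the remaining sum. Since $\sum_ka_ka_{k+1}\le\sum_ka_k^2\le D_J$, we get
\[
\Big(\sum_ka_k\Big)^2\lesssim D_J+O_J.
\]

\subsection{The diagonal terms}

Let $G\supsetneq F$, and let $S\in\mathfrak{C}(G)$ contain $J$. The intervals $I_k'$ with $G_k=G$ are pairwise disjoint subsets of $G\setminus S$. By additivity of $\beta$, \eqref{E2} and \eqref{quasi},
\[
\sum_JD_J\le\sum_G\alpha_G^2\sum_{S\in\mathfrak{C}(G)}\sum_{J\subset S}\beta(G\setminus S,J)^2\lesssim\|f\|_u^2.
\]

\subsection{The off-diagonal terms}

For a term $a_ka_l$ of $O_J$, write $K=I_{k+1}$, $I=I_l$, $L=I_{l+1}$ and $G=G_l$. Then $J\subset L\in\mathcal{W}(I)$. We have $\pi I\subset G\cap K$ because $l\ge k+2$. We have $G\subset\widehat K=I_k$ because $G_l\subsetneq G_k$. Also $\alpha_{G_k}\le\Phi$ on $\widehat K'$. So \eqref{mono} gives
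\[
a_ka_l\le\alpha_G\,\Lambda_K\,\lambda_L\,e_J,\qquad\text{where }\Lambda_K=\int_{\widehat K'}\frac{\Phi(z)\,d\sigma(z)}{\dist(z,K)^2}.
\]

Since $|\triangle^\omega_JZ|\le|J|\one_J$, we have $\sum_{J\subset L}e_J\lesssim|L|^2\tw(L)$. Since $\lambda_L\le\sigma(I')/|L|^2$, it follows that
\[
\sum_{L\in\mathcal{W}(I)}\lambda_L\sum_{J\subset L}e_J\lesssim\tw(I)\,\sigma(I').
\]
As $I$ ranges over the left intervals with $\pi I\subset G\cap K$, the rectangles $I\times I'$ are pairwise disjoint. They lie in $\{(x,y)\in(G\cap K)^2:x<y\}$. Hence
\begin{equation}\label{off}
\sum_JO_J\lesssim\sum_{G\in\mathcal{F}}\alpha_G\int_G\ \sum_{K:\ y\in K,\ G\subset\widehat K}\Lambda_K\,\tw\big(\{x\in G\cap K:x<y\}\big)\,d\sigma(y).
\end{equation}

Fix $G$ and $y\in G$, and put $r=|G\cap K|$. At most one $K$ in the inner sum is strictly contained in $G$. Indeed, if $K_1\subsetneq K_2\subsetneq G$ were two of them, then $\widehat{K_1}\subset K_2$ could not contain $G$. So $r$ takes at most two values.

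The intervals $\widehat K'$ are pairwise disjoint and lie to the right of $y$. For $z\in\widehat K'$ we have $r+z-y\le3\dist(z,K)$. The inner sum in \eqref{off} is therefore at most a constant times
\[
\sup_{r>0}\ \tw([y-r,y))\int_{z\ge y}\frac{\Phi(z)u(z)}{(r+z-y)^2}\,d\ts(z).
\]
The kernel here decreases in $z$, so it is a superposition of indicators of intervals $[y,s)$. Thus this expression is at most
\[
M_{\ts}(\Phi u)(y)\ \sup_{r>0}\ \tw([y-r,y))\int_{z\ge y}\frac{d\ts(z)}{(r+z-y)^2}\lesssim M_{\ts}(\Phi u)(y),
\]
by Lemma \ref{tail} for the interval $[y-r,y)$. Substituting in \eqref{off} and using \eqref{quasi},
\[
\sum_JO_J\lesssim\int\Phi\,M_{\ts}(\Phi u)\,d\sigma\le\|\Phi\|_u\|M_{\ts}(\Phi u)\|_{L^2(\ts)}\lesssim\|\Phi\|_u^2\lesssim\|f\|_u^2.
\]
This proves \eqref{target} for the far form.

\section{Stopping form}\label{sec:stop}

Fix $F\in\mathcal{F}$. If $J\in\mathcal{C}(F)$ and $\sigma(J)=0$, then $\beta(F\setminus J,J)=0$ by \eqref{E1}, and $J$ contributes nothing. Let $\mathcal{C}$ be the set of $J\in\mathcal{C}(F)$ with $\sigma(J)>0$. It is closed under passing to ancestors within $F$.

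\begin{proposition}\label{stop}
For every dyadic step function $h$,
\[
\sum_{J\in\mathcal{C}}\Big(\sum_{\substack{J\subset I\subsetneq F\\I\ \mathrm{left}}}|E_Jh-E_{\pi I}h|\,\beta(I',J)\Big)^2\lesssim\|h\|_u^2.
\]
\end{proposition}

Take $h=\sum_{K\in\mathcal{C}(F)}\triangle^\sigma_Kf$. For this $h$ the differences of averages agree with those of $f$. Summing in $F$ with \eqref{square} then gives \eqref{target} for the stopping form. The rest of this section proves the proposition.

Let $\mathcal{L}$ be the set of $L\in\mathcal{C}$ that belong to $\mathcal{W}(I)$ for some left interval $I\subsetneq F$. In the inner sum, at most one $I$ has $J\in\partial(I)$. The other intervals $I$ are the $\widehat L$ with $J\subset L\in\mathcal{L}$. Put $\delta_L=|E_Lh-E_{\pi\widehat L}h|$. By \eqref{mono}, the left side in the proposition is at most $3(\Sigma_0+\Sigma_1+\Sigma_2)$, where
\begin{align*}
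\Sigma_0&=\sum_{\substack{I\subsetneq F\\I\ \mathrm{left}}}\ \sum_{J\in\partial(I)\cap\mathcal{C}}|E_Jh-E_{\pi I}h|^2\beta(I',J)^2,\\
\Sigma_1&=\sum_{J\in\mathcal{C}}e_J\Big(\sum_{J\subset L\in\mathcal{L}}\lambda_L\delta_L\Big)^2,\\
\Sigma_2&=\sum_{J\in\mathcal{C}}e_J\Big(\sum_{J\subset L\in\mathcal{L}}\lambda_L|E_Jh-E_Lh|\Big)^2.
\end{align*}

\subsection{The boundary chains}

Put
\[
h^\partial_I=\triangle^\sigma_{\pi I}h+\sum_{K\in\partial(I)}\triangle^\sigma_Kh.
\]
By \eqref{count} and \eqref{square}, $\sum_I\|h_I^\partial\|_u^2\lesssim\|h\|_u^2$. If $J\in\mathcal{C}$ belongs to $\partial(I)$ or to $\mathcal{W}(I)$, then $E_Jh-E_{\pi I}h=E_Jh_I^\partial$. Since $h_I^\partial$ is constant on each of the disjoint intervals $L\in\mathcal{W}(I)$, we get
\begin{equation}\label{delta}
\sum_{L\in\mathcal{L}}\delta_L^2\,\nu(L)\le\sum_I\|h_I^\partial\|_u^2\lesssim\|h\|_u^2.
\end{equation}

Fix a left interval $I\subsetneq F$ and any $Q\in\mathcal{D}$. Let $J_0$ be the largest member of $\partial(I)\cap\mathcal{C}$ inside $Q$, if there is one. Since $I'\subset F\setminus J_0$, \eqref{E1} gives
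\[
\sum_{J\in\partial(I)\cap\mathcal{C},\ J\subset Q}\beta(I',J)^2\le\sum_{J\subset J_0}\beta(F\setminus J_0,J)^2\lesssim\nu(Q).
\]
By \eqref{Carl}, $\Sigma_0\lesssim\sum_I\|h^\partial_I\|_u^2\lesssim\|h\|_u^2$.

\subsection{A family of Carleson measures}

For $Q\in\mathcal{C}$ define
\[
b_Q=\sum_{Q\subset L\in\mathcal{L}}\lambda_L.
\]
This quantity increases as $Q$ decreases. The intervals $\widehat L'$ that occur in it are pairwise disjoint subsets of $F\setminus Q$. So for $J\subset Q$, \eqref{mono} and additivity give $b_Qe_J^{1/2}\le4\beta(F\setminus Q,J)$. By \eqref{E1},
\[
b_Q^2\sum_{J\subset Q}e_J\lesssim\nu(Q),\qquad Q\in\mathcal{C}.
\]
Apply this to the maximal intervals in the next sum. We obtain the key estimate
\begin{equation}\label{key}
\sum_{J\in\mathcal{C},\ J\subset Q,\ b_J\ge t}e_J\lesssim\frac{\nu(Q)}{t^2},\qquad Q\in\mathcal{D},\ t>0.
\end{equation}

We can now bound $\Sigma_1$. Terms with $\lambda_L=0$ may be dropped. If $J\subset L$ then $b_J\ge\lambda_L$. Summing \eqref{key} over $t=2^k\lambda_L$, $k\ge0$, gives
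\[
\sum_{J\in\mathcal{C},\ J\subset L}e_Jb_J\lesssim\frac{\nu(L)}{\lambda_L}.
\]
By Cauchy--Schwarz and \eqref{delta},
\[
\Sigma_1\le\sum_{L\in\mathcal{L}}\lambda_L\delta_L^2\sum_{J\in\mathcal{C},\ J\subset L}e_Jb_J\lesssim\sum_{L\in\mathcal{L}}\delta_L^2\,\nu(L)\lesssim\|h\|_u^2.
\]

\subsection{Summing over levels}

For $j\in\mathbb{Z}$ put
\begin{gather*}
\mathcal{C}_j=\{Q\in\mathcal{C}:2^j\le b_Q<2^{j+1}\},\\
h_j=\sum_{Q\in\mathcal{C}_j}\triangle^\sigma_Qh,\qquad m_j(J)=\max_{Q\supset J}|E_Qh_j|.
\end{gather*}
By \eqref{square}, $\sum_j\|h_j\|_u^2\lesssim\|h\|_u^2$. Intervals with $b_J=0$ do not contribute to $\Sigma_2$.

Let $J\in\mathcal{C}_k$ and $J\subset L\in\mathcal{L}$, with $\lambda_L>0$. Every $Q$ between $J$ and $L$ satisfies $b_L\le b_Q\le b_J$. Therefore
\[
|E_Jh-E_Lh|=\Big|\sum_{j\le k,\ 2^{j+1}>b_L}(E_Jh_j-E_Lh_j)\Big|\le2\sum_{j\le k,\ 2^{j+1}>b_L}m_j(J).
\]
Consider the sum of $\lambda_L$ over those $L\supset J$ with $b_L<2^{j+1}$. It equals $b_L$ for the smallest such $L$, so it is less than $2^{j+1}$. Hence
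\[
\Big(\sum_{J\subset L\in\mathcal{L}}\lambda_L|E_Jh-E_Lh|\Big)^2\le\Big(4\sum_{j\le k}2^jm_j(J)\Big)^2\lesssim2^k\sum_{j\le k}2^jm_j(J)^2.
\]
By \eqref{key} with $t=2^k$ and the embedding \eqref{Carl},
\[
\sum_{J\in\mathcal{C}_k}e_J\,m_j(J)^2\lesssim2^{-2k}\|h_j\|_u^2.
\]
Altogether,
\[
\Sigma_2\lesssim\sum_j\|h_j\|_u^2\sum_{k\ge j}2^{j-k}\lesssim\|h\|_u^2.
\]
This proves Proposition \ref{stop}, and with it \eqref{goal}.

\section{Completion of the proof}\label{sec:end}

It remains to restore the truncations. If $\varepsilon\ge|T|$ there is nothing to prove. Otherwise, partition $T$ into dyadic intervals $K$ of a common length with $|K|\le\varepsilon<2|K|$. The truncated kernel vanishes on each $K\times K$. So by \eqref{real},
\begin{align*}
\langle H^\varepsilon_\sigma f,g\rangle_\omega={}&\B(f,g)-\sum_K\B(\one_Kf,\one_Kg)\\
&-\sum_{K\ne L}\int_L\int_K\one_{\{|y-x|\le\varepsilon\}}\frac{f(y)g(x)}{y-x}\,d\sigma(y)\,d\omega(x),
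\end{align*}
where $K$ and $L$ run over the partition. The first two terms are controlled by \eqref{goal} and Cauchy--Schwarz. In the last sum, each interval is paired nontrivially with at most four others. Lemma \ref{sep} and Cauchy--Schwarz bound it by $C\|f\|_u\|g\|_v$.

This proves Theorem \ref{weighted}, and hence Theorems \ref{main} and \ref{conj} and Corollary \ref{scalar}. \qed

\section{Concluding remarks}

The exponents $p$ and $q$ enter the sufficiency proof only in Section \ref{sec:fact}. The rest takes place in Hilbert space. The special case $u=v=1$ is a deterministic proof of the two weight $L^2$ theorem.

The order of the line is used in Lemma \ref{tail}, in the positivity of $\beta$, and in the nesting of left intervals. We make no claim about Riesz transforms in higher dimensions. It is also essential in Lemma \ref{tail} that testing is assumed on all intervals. Testing on the standard dyadic grid alone says nothing about measures carried by opposite half-lines.

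We do not know whether, for $p=q\ne2$, scalar local testing together with the quadratic Muckenhoupt conditions is sufficient.

\end{document}
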